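\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,mathtools,enumitem}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks,linkcolor=black,citecolor=black]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)}}

\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\DeclarePairedDelimiter\norm{\lVert}{\rVert}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calK}{\mathcal{K}}
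\newcommand{\calR}{\mathcal{R}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathop{}\!\mathrm{d}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\exc}{exc}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Entrance laws and convergence without averaging]{Expanding random walks on homogeneous spaces: Entrance laws and convergence without averaging}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a real Lie group, $\Lambda<G$ a lattice and $\mu$ a probability measure on $G$ with finite first moment. Suppose that $\mu$ is $H$-expanding in the sense of Prohaska--Sert--Shi, or that it generates a group whose adjoint image has a Zariski connected semisimple closure without compact factors. We determine the asymptotics of $\mu^{*n}*\delta_x$ for every $x\in G/\Lambda$, with no Ces\`aro average. Apart from a rotation on a compact abelian factor, which is absent when $\mu$ is aperiodic, the sequence converges to the homogeneous measure on the orbit closure of $x$. This answers a question of Benoist--Quint, under a moment condition whose order cannot be lowered. The result is deduced from a rigidity theorem for entrance laws, which we prove by an exponential drift argument that does not use stationarity.
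\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $G$ be a real Lie group, $\Lambda<G$ a lattice and $X=G/\Lambda$. A probability measure $\mu$ on $G$ drives a random walk on $X$, whose position after $n$ steps from $x$ has law $\mu^{*n}*\delta_x$. Under a semisimplicity assumption, Benoist--Quint~\cite{bq1,bq2,bq3} classified the stationary measures of this walk and deduced that the Ces\`aro means of $\mu^{*n}*\delta_x$ converge to a homogeneous measure. Eskin--Lindenstrauss~\cite{el} extended the classification. Building on their work, Prohaska--Sert--Shi~\cite{pss} carried the whole theory over to $H$-expanding measures, which may live on parabolic or even solvable subgroups.

The average appears in these theorems because limits of Ces\`aro means are stationary, while limits of $\mu^{*n}*\delta_x$ have no evident reason to be. Benoist--Quint asked whether it can be removed~\cite[Question~3]{takagi}, and the question is raised again for $H$-expanding measures in~\cite[\S7.2]{pss}. We answer it in both settings.

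Write $\Gamma$ for the closed subgroup generated by $\supp\mu$, and put
\[
\ell(g)=1+\log\max\{\norm{\Ad g},\norm{\Ad g^{-1}}\}.
\]
We always assume that $\mu$ has a \emph{finite first moment}, i.e.\ $\int\ell\dd\mu<\infty$. The measure $\mu$ is \emph{uniformly expanding} on a finite-dimensional real representation $V$ of $\Gamma$ if each nonzero $v\in V$ satisfies $\liminf\frac1n\log\norm{g_n\dotsm g_1v}>0$ for $\mu^{\N}$-a.e.\ $(g_i)_i$. Our results hold under either of the following assumptions.
\begin{enumerate}[label=(\Alph*)]
\item $\Gamma$ lies in a connected semisimple subgroup $H\leq G$ with finite center and no compact factors, and $\mu$ is \emph{$H$-expanding}: it is uniformly expanding on every representation of $H$ without nonzero fixed vectors.
\item The Zariski closure $H$ of $\Ad(\Gamma)$ is semisimple, Zariski connected and has no compact factors.
\end{enumerate}

A closed set $Y\subset X$ is a \emph{homogeneous subspace} if it carries a probability measure $\nu_Y$ whose stabilizer $\Stab_G(\nu_Y)$ has $Y$ as an orbit. Let $\calS(\Gamma)$ be the set of those $Y$ for which $\nu_Y$ is $\Gamma$-invariant and ergodic. For such $Y$, the group $S_Y=\Gamma\Stab_G(\nu_Y)^\circ$ is transitive on $Y$. To describe periodicity, let $S_Y^1$ be the smallest closed normal subgroup of $S_Y$ that contains the stabilizers of the points of $Y$ and the elements $g^{-1}g'$ with $g,g'\in\supp\mu$. The group
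\[
A_Y=S_Y/S_Y^1
\]
is a quotient of $Y$, so it has finite Haar measure and is compact. All of $\supp\mu$ maps to one element of $A_Y$. By ergodicity this element generates a dense subgroup, so $A_Y$ is abelian.

\subsection{Equidistribution}
On the factor $A_Y$ the walk is a deterministic rotation. Our main theorem says that nothing else stands in the way of convergence.

\begin{thm}\label{thm:main}
Assume \textup{(A)} or \textup{(B)} and let $x\in X$. Then $Y=\overline{\Gamma x}$ belongs to $\calS(\Gamma)$. If $\nu_x^1$ is the homogeneous measure on $S_Y^1x$, then for any $g\in\supp\mu$
\[
\mu^{*n}*\delta_x-(g^n)_*\nu_x^1\longrightarrow0\qquad(n\to\infty)
\]
in the weak* topology. In particular, $\mu^{*n}*\delta_x$ converges if and only if $A_Y$ is trivial, and the limit is then $\nu_Y$.
\end{thm}

Call $\mu$ \emph{aperiodic} if $\supp\mu$ lies in no coset of a proper closed normal subgroup of $\Gamma$.

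\begin{cor}\label{cor:main}
\leavevmode
\begin{enumerate}
\item If $\mu$ is aperiodic and satisfies \textup{(A)} or \textup{(B)}, then $\mu^{*n}*\delta_x\to\nu_{\overline{\Gamma x}}$ for every $x\in X$.
\item Let $G$ be connected and semisimple with finite center and no compact factors, let $\Lambda$ be irreducible, and assume \textup{(A)} with $H$ non-trivial and normal in $G$. Then $\mu^{*n}*\delta_x$ converges to the Haar measure $m_X$ for every $x$ with infinite $\Gamma$-orbit.
\end{enumerate}
\end{cor}

The Ces\`aro version of Theorem~\ref{thm:main} is \cite[Theorem~1.6(ii)]{pss} in case~(A), and is due to Benoist--Quint~\cite{bq3} in case~(B). The passage to a first moment is due to B\'enard--de Saxc\'e~\cite{bds}; see also \cite[Remark~1.5]{pss}.

Without the average, the following cases were known. B\'enard~\cite{benard} treated aperiodic measures satisfying (B) that have two convolution powers which are not mutually singular. This excludes, for example, measures on free generators of a semigroup. Tori and certain nilmanifolds are covered by the work of Bourgain--Furman--Lindenstrauss--Mozes~\cite{bflm} and its extensions, such as~\cite{hs}. B\'enard--He~\cite{bh} settled the case of Zariski dense measures with finite exponential moments on a simple group $G$, and they note there that case~(B) was open in general. Particular triangular walks are handled in~\cite{bhz,kl,klw}. Most of these works also give a rate of convergence, whereas our method gives none.

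In \S\ref{sec:examples} we show that $A_Y$ can be infinite, and that the theorem fails if the first moment is replaced by a moment of any order less than one.

\subsection{Rigidity of entrance laws}
An \emph{entrance law} is a sequence $(\nu_n)_{n\ge0}$ of probability measures with
\[
\nu_n=\mu*\nu_{n+1}\qquad\text{for all }n\ge0.
\]
Here $\nu_n$ is to be read as the distribution $n$ steps in the past. Stationary measures are the constant entrance laws, and every limit point of $\mu^{*n}*\delta_x$ is the first term of an entrance law. Theorem~\ref{thm:main} will be deduced from the following non-stationary counterpart of measure rigidity.

\begin{thm}\label{thm:entrance}
Assume \textup{(A)} or \textup{(B)}. Let $Y\in\calS(\Gamma)$ and let $(\nu_n)_n$ be an entrance law on $Y$ with $\frac1n\sum_{k<n}\nu_k\to\nu_Y$. Then every $\nu_n$ is $S_Y^1$-invariant. In particular, if $A_Y$ is trivial, then $\nu_n=\nu_Y$ for all $n$.
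\end{thm}

\subsection{Translates of fractal measures}
Let $H$ be as in (A) and let $(a(t))_{t\in\R}$ be an $\Ad$-diagonalizable one-parameter subgroup of $H$. Let $U$ be a connected subgroup of the unstable horospherical subgroup of $a(1)$, normalized by all $a(t)$. Suppose that $U$ is \emph{$a(1)$-expanding}, meaning that $a(-n)v\to0$ for each $U$-fixed vector $v$ in a non-trivial irreducible representation of $H$.

\begin{cor}\label{cor:fractal}
Let $\mu$ be a probability measure on $a(1)U$ with $\int e^{\delta\ell}\dd\mu<\infty$ for some $\delta>0$, such that the Zariski closure of $\Ad(\Gamma)$ contains $\Ad(U)$. Let $\eta$ be the law of $\lim_na(-n)g_n\dotsm g_1\in U$ under $\mu^\N$. Then for every $x\in X$
\[
\int_U\delta_{a(t)ux}\dd\eta(u)\longrightarrow\nu_{\overline{Hx}}\qquad(t\to\infty).
\]
\end{cor}

For these measures, \cite[Theorem~1.11]{pss} gives convergence after averaging over $t$. They include the McMullen measures on the carpets of \cite[Theorem~1.12]{pss}. For self-similar and product-type measures on the space of lattices, effective results are known~\cite{bhz,zhang}.

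\subsection{The method}
We follow the exponential drift of Benoist--Quint~\cite{bq1,bq2}. The last $n$ steps of the walk are resampled, a reverse martingale provides an invariant of this operation, and two nearby points are watched as they separate. Our starting observation is that stationarity is not needed for this, provided that the resampled path has exactly $n$ steps and expands by the same amount as the original one.

In~\cite{bq2} paths are matched in this way by a local limit theorem, which is not available for $H$-expanding measures. The argument of~\cite{el} uses paths of different lengths. We work with the subspaces that appear in~\cite{el} and in the work of Eskin--Mirzakhani~\cite{em} as inert subspaces, and we condition on the entire linear cocycle on them. This costs only $o(n)$ entropy. As in the entropy criterion of Kaimanovich--Vershik~\cite{kv}, the first resampled steps are then almost unaffected (\S\ref{sec:frames}). A covering argument shows that the drift can be stopped at the right size (\S\ref{sec:drift}). The proof ends with Ratner's theorem~\cite{ratner} and linearization in the style of Dani--Margulis~\cite{dm} (\S\ref{sec:rigidity}). The classification of stationary measures is used as an input.

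\section{Expansion: Notation and basic properties}\label{sec:basic}
We write $gv$ for the action in any representation, including the adjoint one. All representations that occur satisfy $\log\norm{g^{\pm1}}=O(\ell(g))$. Put $A_\mu\phi(y)=\int\phi(gy)\dd\mu(g)$. Let $B=\Gamma^\N$, let $\beta=\mu^{\N}$, and let $T$ be the shift on $B$. For $a,b\in B$ we write $b_{m,n}=b_m\dotsm b_n$ and $a_{n,1}=a_n\dotsm a_1$.

\begin{de}
A representation $V$ of $\Gamma$ is \emph{split} if $V=V^0\oplus V^+$, where $V^0$ is the space of fixed vectors and $V^+$ is an invariant subspace on which $\mu$ is uniformly expanding. We then write $v=v^0+v^+$.
\end{de}

Under (A), every representation of $H$ is split, with $H$-invariant summands. Under (B), the same holds for algebraic representations by Furstenberg's theorem; see \cite[\S3.1]{pss}. Whenever the Lie algebra $\g$ of $G$ is split, we use a Euclidean norm on it with $\g^0\perp\g^+$ and $\norm{[v,w]}\le\norm v\norm w$.

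\begin{lem}\label{lem:subquotient}
Invariant subspaces of split representations are split. If all $\bigwedge^k\g$ are split and $\mathfrak n\subset\g$ is an invariant subspace on which $\Gamma$ has determinant $\pm1$, then all $\bigwedge^k(\g/\mathfrak n)$ are split.
\end{lem}
\begin{proof}
Let $W\subset V$ be invariant. Composing $v\mapsto v^0$ with a projection $V^0\to W\cap V^0$ gives an equivariant projection of $W$ onto $W\cap V^0$. Nonzero vectors in its kernel have $v^+\ne0$, so they are expanded. For the second claim, a volume vector of $\mathfrak n$ is not expanded, hence is fixed. Wedging with it embeds $\bigwedge^k(\g/\mathfrak n)$ equivariantly in $\bigwedge^{k+\dim\mathfrak n}\g$.
\end{proof}

A first moment does not give exponential large deviation estimates. It does so once the large steps are accounted for separately.

\begin{lem}\label{lem:deviation}
Let $\Gamma$ act on a standard Borel space $\Sigma$, and let $u\colon\Sigma\to\R$ be Borel with $\abs{u(gy)-u(y)}\le C\ell(g)$. Suppose that $A_\mu^{n_1}u\le u-c$ on a Borel set $\Sigma'$, for some $n_1\in\N$ and $c>0$. Then there are $\delta>0$ and $\psi\in L^1(\mu)$ with $\int\psi\dd\mu<0$ such that, uniformly in $y$, $n$ and $t$, the trajectory $y_k=g_k\dotsm g_1y$ satisfies
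\[
\mu^{\otimes n}\Bigl\{y_0,\dots,y_{n-1}\in\Sigma'\text{ and }u(y_n)-u(y)\ge\sum_{k\le n}\psi(g_k)+t\Bigr\}=O(e^{-\delta t}).
\]
\end{lem}
\begin{proof}
The function $\frac1{n_1}\sum_{k<n_1}A_\mu^ku$ differs from $u$ by a bounded amount. Replacing $u$ by it and enlarging $C$, we may assume $A_\mu u\le u-4s$ on $\Sigma'$, where $s>0$. Choose $M$ with $C\int\ell\,1_{\ell>M}\dd\mu\le s$, and put $\psi=C\ell\,1_{\ell>M}-2s$. Then
\[
u(gy)-u(y)-\psi(g)\le\bigl(u(gy)-u(y)\bigr)1_{\ell(g)\le M}+2s.
\]
The right-hand side is uniformly bounded, and its mean is at most $-s$ when $y\in\Sigma'$. Hence $\int e^{\delta(u(gy)-u(y)-\psi(g))}\dd\mu(g)\le1$ on $\Sigma'$ for small $\delta$. Iterate and apply Markov's inequality.
\end{proof}

If $\mu$ is uniformly expanding on $V$, then $u=-\log\norm\cdot$ satisfies the hypothesis with $\Sigma'=\Sigma=V\setminus\{0\}$, by \cite[Proposition~2.2]{pss}. So, uniformly in $w\neq0$,
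\begin{equation}\label{eq:deviation}
\beta\Bigl\{\log\frac{\norm{b_{1,n}w}}{\norm w}\le-\sum_{k\le n}\psi(b_k)-t\Bigr\}=O(e^{-\delta t}).
\end{equation}

We will use the following known results. Let $L$ be the centralizer of $\Gamma$ in $G$.

\begin{thm}\label{thm:known}
Assume \textup{(A)} or \textup{(B)}.
\begin{enumerate}
\item The ergodic $\mu$-stationary probability measures on $X$ are the $\nu_Y$ with $Y\in\calS(\Gamma)$, and the Lie algebra of each $S_Y$ is $H$-invariant.
\item The set $\calS(\Gamma)$ is a countable union of $L$-orbits.
\item The measure $\mu\otimes\mu$ on $G\times G$ satisfies the same assumption, with the group $H\times H$.
\end{enumerate}
\end{thm}

In case~(A) these are Theorem~1.1, Proposition~5.1 and Proposition~2.10(iv) of~\cite{pss}. In case~(B), part~(i) is due to~\cite{bq2} for compactly supported $\mu$ and to~\cite{el} in general; see also \cite[Theorem~C]{bds}. Part~(ii) is \cite[Proposition~2.1]{bq3} for compactly generated $\Gamma$, a restriction removed by the last paragraph of the proof of \cite[Proposition~5.1]{pss}; compare \cite[Lemma~6.1]{bds}. For (iii), the Zariski closure in question projects onto both factors and meets each of them in a normal subgroup with abelian quotient, so it is $H\times H$.

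\section{Recurrence}\label{sec:recurrence}
This section shows that the walk avoids the cusps and smaller homogeneous subspaces. We run time backwards from the endpoint, which is the form needed later.

A \emph{walk of length $N\le\infty$} on $X$ is a random pair $(b,x)\in B\times X$ such that $b$ has law $\beta$ and, writing
\[
x_n=b_{1,n}^{-1}x,
\]
the word $(b_1,\dots,b_n)$ is independent of $(T^nb,x_n)$ for each finite $n\le N$. For an infinite walk, the laws $\nu_n$ of $x_n$ form an entrance law. Every entrance law arises in this way, by Kolmogorov's extension theorem. By martingale convergence, the conditional law of $x$ given $b$ is $\nu_b=\lim_n(b_{1,n})_*\nu_n$.

For a compact set $Z\subset X$ put
\[
\exc_Z(m)=\sum_{m<i\le k}\ell(b_i),\qquad\text{where }k=\min\{k'\ge m: x_{k'}\in Z\},
\]
and $\exc_Z(m)=\infty$ if there is no such $k$. This is a function of $(T^mb,x_m)$.

\subsection{Excursions into the cusps}
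We need the logarithmic form of the Benoist--Quint height function~\cite{bqrec}, which B\'enard--de Saxc\'e~\cite{bds} used in case~(B). A proof covering both cases is given in Appendix~\ref{app}.

\begin{prop}\label{prop:height}
Assume \textup{(A)} or \textup{(B)} and let $Z_0\subset X$ be compact. There is a Borel function $u\colon X\to[0,\infty]$, bounded on $Z_0$ and with relatively compact sublevel sets, and there are constants $C,R,n_1$ such that $u(gy)\le u(y)+C\ell(g)$ for all $g\in\Gamma$, $y\in X$, and $A_\mu^{n_1}u\le u-1$ on $\{R<u<\infty\}$.
\end{prop}

\begin{lem}\label{lem:excursion}
Assume \textup{(A)} or \textup{(B)}. For each compact $Z_0$ there is a compact $Z$ with the following property. Given $\tau,\eps>0$, there is $m_0$ such that for every walk, of any length $N$, the following holds with probability at least $1-\eps$: if $m\ge m_0$ and $x_k\in Z_0$ for some $k\in[m,N]$, then $\exc_Z(m)\le\tau m$.
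\end{lem}
\begin{proof}
Enlarge $R$ so that $u\le R$ on $Z_0$, and let $Z$ be the closure of $\{u\le R\}$. Apply Lemma~\ref{lem:deviation} with $\Sigma=\{u<\infty\}$ and $\Sigma'=\{R<u<\infty\}$. Write $\int\psi\dd\mu=-2c$ and $\tau'=\tau/(2\int\ell\dd\mu)$. By the law of large numbers, if $m_0$ is large, then with probability at least $1-\eps/2$ we have, for all $m\ge m_0$ and $k>(1+\tau')m$,
\[
\sum_{m<i\le(1+\tau')m}\ell(b_i)\le\tau m,\qquad C\ell(b_k)+\sum_{m<i<k}\psi(b_i)\le-c(k-m).
\]
Suppose this holds and the conclusion fails at $m$. Let $k\le N$ be the first index $\ge m$ with $u(x_k)\le R$. Then $k>(1+\tau')m$, the points $x_{k-1},\dots,x_m$ lie in $\Sigma'$, and
\[
u(x_m)-u(x_{k-1})\ge-C\ell(b_k)\ge\sum_{m<i<k}\psi(b_i)+c(k-m).
\]
For given $m$ and $k$ this has probability $O(e^{-\delta c(k-m)})$. The sum over $m\ge m_0$ and $k>(1+\tau')m$ is below $\eps/2$ when $m_0$ is large.
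\end{proof}

\subsection{A last exit estimate}\label{sec:exit}
In this subsection we only assume that $\g$ is split. Take $\psi$ and $\delta$ from \eqref{eq:deviation} for $V=\g^+$, and let $\tau>0$ satisfy $\int\psi\dd\mu<-2\tau$. For a walk of length $N$, let $\calR(Z,m_0)$ be the event that for all finite $m\in[m_0,N]$
\[
\sum_{k\le m}\psi(b_k)\le-2\tau m,\qquad\ell(b_m)\le\tau m/4,\qquad\exc_Z(m)\le\tau m/4.
\]
For a walk on $X\times X$, we apply this definition to the first coordinate.

\begin{lem}\label{lem:exit}
Let $\tilde X$ be $X$ or $X\times X$, and let $\Xi\subset\tilde X\times\g$ be closed and $\Gamma$-invariant, with fibers $\Xi(y)$. Let $0<r\le1$. Suppose that $\Xi(y)$ contains at most $D$ vectors of norm $\le2r$ whenever the first coordinate of $y$ lies in $Z$. Let $m_0$ be large in terms of $r$ and $\tau$, let $m_0\le n<N<\infty$, and let $(b,y)$ be a walk of length $N$ on $\tilde X$. Then the probability that $\calR(Z,m_0)$ holds and some $v\in\Xi(y)$ satisfies
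\[
\norm v<r,\qquad\norm{b_{1,n}^{-1}v^+}<e^{-\tau n},\qquad\norm{b_{1,N}^{-1}v^+}\ge e^{-\tau N}
\]
is $O(De^{-\delta\tau n})$. The implied constant depends only on $\mu$ and $\tau$.
\end{lem}
\begin{proof}
Let $m\in(n,N]$ be the first index for which $w=b_{1,m}^{-1}v$ has $\norm{w^+}\ge e^{-\tau m}$. The bound on $\ell(b_m)$ gives
\begin{equation}\label{eq:candidates}
w\in\Xi(y_m),\qquad\norm{w^0}<r,\qquad e^{-\tau m}\le\norm{w^+}\le e^{-\tau m/2}.
\end{equation}
Now fix $m$ and condition on $(T^mb,y_m)$. If $\exc_Z(m)\le\tau m/4$, some $\gamma\in\Gamma$ with $\norm{\Ad\gamma}\le e^{\tau m/4}$ moves the first coordinate of $y_m$ into $Z$. Every $w$ as in \eqref{eq:candidates} has $\norm{\gamma w}\le2r$, so there are at most $D$ such vectors. For each of them, $\norm{b_{1,m}w^+}\le1$ and $\sum_{k\le m}\psi(b_k)\le-2\tau m$ together imply the event in \eqref{eq:deviation} with $t=\tau m$. Summing over $m>n$ gives the claim.
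\end{proof}

\subsection{Limit measures}
The next proposition is proved along the lines of \cite[\S7.2]{pss}, with Lemma~\ref{lem:exit} in place of a second height function.

\begin{prop}\label{prop:limits}
Assume \textup{(A)} or \textup{(B)} and let $x\in X$. Then the sequence $(\mu^{*n}*\delta_x)_n$ is tight and $Y_x=\overline{\Gamma x}$ belongs to $\calS(\Gamma)$. The only stationary measure in the closed convex hull $\mathcal M_x$ of the limit points of this sequence is $\nu_{Y_x}$.
\end{prop}
\begin{proof}
Take $Z$ from Lemma~\ref{lem:excursion} for $Z_0=\{x\}$, and consider the walks of length $N$ with $x_N=x$. With probability at least $1-\eps$, their endpoint lies in $b_{1,k}Z$ for some $k$ bounded independently of $N$. This gives tightness.

Let $Y\in\calS(\Gamma)$ with $x\notin LY$. We claim that every $\nu\in\mathcal M_x$ vanishes on $LY$. Let $\mathfrak r$ be an $H$-invariant complement to the Lie algebra of $S_Y$, and put $\Xi(y)=\{v\in\mathfrak r:\exp(-v)y\in Y\}$. Since $Y$ is a closed submanifold, Lemma~\ref{lem:exit} applies with $D=1$ if $r$ is small. For small $r$ the sets
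\[
U_s=\{\exp(v)y:y\in Y,\ v\in\mathfrak r,\ \norm v<r,\ \norm{v^+}<s\}
\]
are open. They all contain $OY$ for one neighborhood $O$ of $e$ in $L$, because the Lie algebra of $L$ is $\g^0$. The closed set $\Xi(x)$ misses $\g^0$, so $\norm{w^+}$ is bounded below for $w\in\Xi(x)$ with $\norm{w^0}\le r$. Hence the last inequality in Lemma~\ref{lem:exit} is automatic for large $N$.

Given $\eps>0$, choose $m_0$ such that $\calR(Z,m_0)$ has probability at least $1-\eps$ for all $N$. Choose $n$ such that the bound of Lemma~\ref{lem:exit} is below $\eps$. Choose $s$ such that $s\norm{\Ad b_{1,n}^{-1}}<e^{-\tau n}$ with probability at least $1-\eps$. Then $\mu^{*N}*\delta_x(U_s)\le3\eps$ for large $N$. It follows that $\nu(OY)=0$. Applying this to the translates $lY$ and covering $L$ by countably many of the resulting neighborhoods proves the claim.

The compact convex set $\mathcal M_x$ is preserved by convolution with $\mu$, so it contains a stationary measure. Let $\nu$ be any such measure. By Theorem~\ref{thm:known}(i),(ii) and the claim, almost every ergodic component of $\nu$ is of the form $\nu_Y$ with $x\in LY$. In particular $x$ lies in some member of $\calS(\Gamma)$. Let $Y'$ be one of least dimension. As $\nu(Y')=1$, almost every $Y$ is contained in $Y'$. By minimality it is open in $Y'$, and by ergodicity it equals $Y'$. So $\nu=\nu_{Y'}$. Since $\nu$ is carried by $\overline{\Gamma x}\subset Y'$, we have $Y'=Y_x$.
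\end{proof}

\section{Frames and resampling}\label{sec:frames}
In this section we set up the resampling procedure and describe its effect on small displacements. We assume only that $\g$ is split and $\g^+\ne0$.

\subsection{Frames}
By Furstenberg--Kifer~\cite{fk} and Hennion~\cite{hennion}, there are a $\Gamma$-invariant flag $\g^+=F_1\supset\dots\supset F_{q+1}=0$ and numbers $\lambda_1>\dots>\lambda_q>0$ with the following properties. The top Lyapunov exponent on $F_j$ is $\lambda_j$, and each $w\in F_j\setminus F_{j+1}$ almost surely grows at this rate.

Think of $b\in B$ as the past and of $a\in B$ as the future, and apply Oseledets' theorem on $F_j$ to the sequence $\dots,b_2,b_1,a_1,a_2,\dots$. For $\beta\otimes\beta$-a.e.\ $(a,b)$ we get
\[
F_j=E_j(b)\oplus E_j'(a).
\]
Here $E_j(b)=b_1E_j(Tb)$ has constant dimension $d_j$, and $\frac1n\log\norm{b_{1,n}^{-1}v}\to-\lambda_j$ uniformly on its unit sphere. On $E_j'(a)$ the exponents of $a_{n,1}$ are smaller than $\lambda_j$. Thus $F_{j+1}\subset E_j'(a)$, while a given $w\in F_j\setminus F_{j+1}$ is almost surely outside $E'_j(a)$.

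Let $\pi_j(a,b)\colon F_j\to E_j(b)$ be the projection along $E_j'(a)$. The sum $E(b)=\bigoplus_jE_j(b)$ is direct. Its elements are $\operatorname{ad}$-nilpotent, because automorphisms of $\g$ contract them to $0$. We fix $\tau>0$ as in \S\ref{sec:exit}, so small that $\lambda_q\ge4\tau$ and that all exponents on $E_j'(a)$ are at most $\lambda_j-4\tau$. In particular $\lambda_j-\lambda_{j+1}\ge4\tau$ for $j<q$.

Let $\calF$ be the space of injective linear maps $\theta\colon\R^d=\bigoplus_j\R^{d_j}\to\g$, and let $\theta_j$ be the restriction of $\theta$ to $\R^{d_j}$. The \emph{frames} over $b$ are the elements of
\[
\calF(b)=\{\theta\in\calF:\theta_j(\R^{d_j})=E_j(b)\text{ for all }j\}.
\]
The group $\Theta=\prod_j\GL_{d_j}(\R)$ acts simply transitively on $\calF(b)$ from the right. Its Haar measure gives a measure on $\calF(b)$, and the maps $\theta\mapsto b_1^{-1}\theta$ preserve these measures. With inverses taken on the image, put
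\[
f(\theta)=c\prod_j\max\{\norm{\theta_j},\norm{\theta_j^{-1}}\}^{-k_0},\qquad f_n(\theta)=\int f(g\theta)\dd\mu^{*n}(g).
\]
Here $k_0$ is so large that $f$ and $f\log f$ are integrable on $\calF(b)$, and $c$ makes $f$ a probability density there. Neither constant depends on $b$.

Given an infinite walk $(b,x)$, choose $\theta\in\calF(b)$ with density $f$, independently of $x$ given $b$. Write
\[
\omega=(b,\theta),\qquad p=(b,\theta,x),\qquad\theta^{(n)}=b_{1,n}^{-1}\theta,\qquad T^np=(T^nb,\theta^{(n)},x_n),
\]
and let $\PP$ be the law of $p$. Let $\beta_n^\omega$ be the probability measure on $B$ with density
\[
a\longmapsto f(a_{n,1}\theta^{(n)})/f_n(\theta^{(n)})
\]
with respect to $\beta$. For $a\in B$ define the \emph{resampled point}
\[
R_n^ap=\bigl((a_n,\dots,a_1,T^nb),\,h_n^a\theta,\,h_n^ax\bigr),\qquad\text{where }h_n^a=a_{n,1}b_{1,n}^{-1}.
\]
By Bayes' formula, the conditional law of $(b_n,\dots,b_1)$ given $T^np$ is the law of $(a_1,\dots,a_n)$ under $\beta_n^\omega$. It does not depend on $x_n$. Consequently,
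\begin{equation}\label{eq:resample}
\text{if }p\sim\PP\text{ and }a\sim\beta_n^\omega,\text{ then }R_n^ap\sim\PP\text{ and }(a,T^nb)\sim\beta\otimes\beta.
\end{equation}

Since each $E_j$ has only one Lyapunov exponent, the frame reveals little about the path.

\begin{lem}\label{lem:entropy}
\leavevmode
\begin{enumerate}
\item For every $\eps>0$, the probability that $\beta_n^\omega\le e^{\eps n}\beta$ tends to $1$.
\item For every $k$, the expected total variation distance between $\mu^{\otimes k}$ and the law of $(a_1,\dots,a_k)$ under $\beta_n^\omega$ tends to $0$ in Ces\`aro mean.
\end{enumerate}
\end{lem}
\begin{proof}
Put $\mathsf h_n=-\E\log f_n(\theta^{(n)})$. Given $T^nb$, the frame $\theta^{(n)}$ has density $f_n$. Let $s_n\in\Theta$ act on $\R^{d_j}$ by $e^{n\lambda_j}$. Then $f(\,\cdot\,s_n)$ is another probability density, so Gibbs' inequality gives
\[
-\log\sup f\le\mathsf h_n\le-\E\log f(\theta^{(n)}s_n).
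\]
The variables $\frac1n\log f(\theta^{(n)}s_n)$ tend to $0$ almost surely. They are uniformly integrable, being $O\bigl(\frac1n\sum_{i\le n}\ell(b_i)+\abs{\log f(\theta)}\bigr)$. Hence $\mathsf h_n=o(n)$. Markov's inequality for $\log(\sup f/f_n(\theta^{(n)}))\ge0$ now gives (i).

The law in (ii) has density $f_{n-k}(a_{k,1}\theta^{(n)})/f_n(\theta^{(n)})$. By \eqref{eq:resample}, its mean relative entropy with respect to $\mu^{\otimes k}$ is $\mathsf h_n-\mathsf h_{n-k}$. These differences tend to $0$ in Ces\`aro mean, and Pinsker's inequality gives (ii).
\end{proof}

\subsection{Norms measuring the drift}
The norm $\norm v_n$ constructed next is the typical size of $h_n^av$.

\begin{prop}\label{prop:norms}
There is $c_1>0$ with the following property. For each $\eps>0$ there are $C\ge1$, measurable sets $\Omega_n$ of pairs $\omega$ with $\liminf_n\frac1n\sum_{k=1}^n\PP(\omega\in\Omega_k)\ge1-\eps$, and for each $\omega\in\Omega_n$ a norm $\norm\cdot_n$ on $\g$, such that:
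\begin{enumerate}
\item $\norm{[v,w]}_n\le\norm v_n\norm w_n$.
\item $\norm v_n\le C\exp\bigl(c_1\sum_{m<k\le n}\ell(b_k)\bigr)\norm v_m$ if $m<n$ and $\omega\in\Omega_m$. This also holds for $m=0$, where $\norm\cdot_0=\norm\cdot$.
\item $\norm{b_{1,n}^{-1}v^+}\le e^{-\tau n}\norm v_n$.
\item For each $v$, the set of $a$ with
\[
C^{-1}\norm v_n\le\norm{h_n^av}\le\norm v_n\quad\text{and}\quad\dist\bigl(h_n^av^+,h_n^a\theta(\R^d)\bigr)\le e^{-\tau n}\norm v_n
\]
has $\beta_n^\omega$-measure at least $1/C$.
\end{enumerate}
\end{prop}
\begin{proof}
\textsc{Step 1: An auxiliary norm.} Let $\calA_j(b)$ be the smallest linear space of maps $F_j\to E_j(b)$ that contains $\pi_j(a,b)$ for $\beta$-a.e.\ $a$, with the operator norm. The common kernel of its elements is $F_{j+1}$. The identity $\pi_j(a,b)=b_1\pi_j((b_1,a),Tb)b_1^{-1}$ gives $\calA_j(b)\subset b_1\calA_j(Tb)b_1^{-1}$ almost surely. The dimensions of the two sides have the same law, so equality holds.

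Let $\pr_j$ be the orthogonal projection onto $F_j\cap F_{j+1}^\perp$. For $w\in F_j$ and $v\in\g$ define
\begin{align*}
Q_{n,j}(w)&=\max\bigl\{\norm{(\theta^{(n)}_j)^{-1}Pw}:P\in\calA_j(T^nb),\ \norm P\le1\bigr\},\\
Q_n(v)&=\norm{v^0}+\max_jQ_{n,j}(\pr_jb_{1,n}^{-1}v^+).
\end{align*}
The law of $T^nb$ does not depend on $n$, and the singular values of $\theta_j^{(n)}$ are $e^{-\lambda_jn+o(n)}$. So with probability tending to $1$,
\begin{equation}\label{eq:O1}
e^{(\lambda_j-\tau)n}\norm{\pr_jw}\le Q_{n,j}(w)\le e^{(\lambda_j+\tau)n}\norm{\pr_jw}\qquad\text{for all }j\text{ and }w\in F_j.
\end{equation}
This implies $\norm{b_{1,n}^{-1}v^+}\le qe^{-3\tau n}Q_n(v)$ and $Q_n(v)\le2e^{(\lambda_1+\tau)n+\ell(b_{1,n})}\norm v$.

Suppose that \eqref{eq:O1} holds at time $m<n$, and put $g=b_{m+1,n}$. The equivariance of $\calA_j$ gives $Q_{n,j}(g^{-1}w')\le e^{2\ell(g)}Q_{m,j}(w')$ for $w'\in F_j$. For $w=b_{1,m}^{-1}v^+$ we have
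\[
\pr_jg^{-1}w\equiv g^{-1}(\pr_jw+w'')\pmod{F_{j+1}},\qquad w''=g\sum_{i<j}\pr_jg^{-1}\pr_iw\in F_j.
\]
By \eqref{eq:O1} and $\lambda_i-\lambda_j\ge4\tau$, we get $Q_{m,j}(w'')\le qe^{2\ell(g)}Q_m(v)$. Therefore
\[
Q_n(v)\le(q+1)e^{4\ell(g)}Q_m(v).
\]

\textsc{Step 2: Non-degeneracy.} By the definition of $\calA_j(b)$ and compactness, there is $c_0>0$ such that, for $b$ in a set of measure at least $1-\eps/2$, we have $\int\min\{1,\abs{\zeta(\pi_j(a,b))}\}\dd\beta(a)\ge4c_0$ for all $j$ and all linear forms $\zeta$ of norm one on $\calA_j(b)$. Consider the corresponding condition
\begin{equation}\label{eq:O2}
\int\min\{1,\abs{\zeta(\pi_j(a,T^nb))}\}\dd\beta_n^\omega(a)\ge3c_0\qquad\text{for all }j\text{ and all unit }\zeta\in\calA_j(T^nb)^*.
\end{equation}
Approximate $\pi_j(a,b)$ in probability by maps $\pi_j^k(a,b)\in\calA_j(b)$ that depend only on $b$ and $a_1,\dots,a_k$. Replacing $\beta_n^\omega$ by $\beta$ changes the integral in \eqref{eq:O2} by an amount whose supremum over $\zeta$ has, by \eqref{eq:resample}, expectation at most
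\[
2\int\min\{1,\norm{\pi_j-\pi_j^k}\}\dd(\beta\otimes\beta)
\]
plus the expected distance in Lemma~\ref{lem:entropy}(ii). Hence this expectation tends to $0$ in Ces\`aro mean. So the probabilities of \eqref{eq:O2} have lower Ces\`aro limit at least $1-\eps/2$.

\textsc{Step 3: The drift.} Write $\pi_j=\pi_j(a,T^nb)$ and $\theta'=h_n^a\theta$. Call $a$ \emph{typical} if, for all $j$,
\[
\pi_j\in\calA_j(T^nb),\qquad\norm{\pi_j},\norm{\theta'},\norm{\theta'^{-1}}\le C_0,\qquad\norm{a_{n,1}(1-\pi_j)|_{F_j}}\le e^{(\lambda_j-3\tau)n}.
\]
By \eqref{eq:resample} and Markov's inequality, if $C_0$ and $n$ are large, then with probability at least $1-\eps/2$
\begin{equation}\label{eq:O3}
\beta_n^\omega\{a\text{ is typical}\}\ge1-c_0.
\end{equation}
For large $n$, let $\Omega_n$ be defined by \eqref{eq:O1}, \eqref{eq:O2} and \eqref{eq:O3}. For the remaining $n\ge1$, let it be empty. For $\omega\in\Omega_n$ put
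\[
\norm v_n=\sup\{\norm{h_n^av}:a\text{ typical}\}.
\]
Then (i) holds because each $h_n^a$ acts by an automorphism of $\g$.

Let $w=b_{1,n}^{-1}v^+$, and let $z\in\R^d$ have components $z_j=(\theta_j^{(n)})^{-1}\pi_j\pr_jw$. For typical $a$, \eqref{eq:O1} gives
\[
\norm{h_n^av^+-\theta'z}=\norm[\Big]{\sum_ja_{n,1}(1-\pi_j)\pr_jw}\le qe^{-2\tau n}Q_n(v).
\]
As $\norm{z_j}\le C_0Q_n(v)$, we obtain $\norm v_n=O(Q_n(v))$.

Conversely, choose $j$ realizing the maximum in $Q_n(v)$. For a suitable unit vector $e$, the linear form $P\mapsto\langle e,(\theta_j^{(n)})^{-1}P\pr_jw\rangle$ on $\calA_j(T^nb)$ has norm $Q_n(v)-\norm{v^0}$. By \eqref{eq:O2}, we have $\norm z\ge c_0(Q_n(v)-\norm{v^0})$ for a set of $a$ of measure at least $2c_0$. By \eqref{eq:O3}, the typical $a$ in this set have measure at least $c_0$. For them, and for large $n$, $\norm{h_n^av}$ is at least a constant times $Q_n(v)$.

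So $\norm\cdot_n$ is comparable to $Q_n$, with constants independent of $n$ and $\omega$, and (iv) follows. Step~1 now gives (iii), and (ii) with $c_1=4+\lambda_1+\tau$.
\end{proof}

\subsection{Tail measures}\label{sec:tail}
The conditional law of $(\theta,x)$ given $T^np$ is the measure
\[
\kappa_n(p)=\int\delta_{(h_n^a\theta,\,h_n^ax)}\dd\beta_n^\omega(a)
\]
on $\calF\times X$. Let $\kappa(p)=\lim_n\kappa_n(p)$ whenever the limit exists and is a probability measure. By reverse martingale convergence this is almost surely the case, and $\kappa(p)$ is the conditional law of $(\theta,x)$ given $\bigcap_n\sigma(T^np)$.

For $z\in\R^d$ put $\Phi_z(\theta,x)=(\theta,\exp(\theta z)x)$, and let $\Phi_z$ act on $p$ without changing $b$. The explicit formula for $\kappa_n$ shows that
\begin{equation}\label{eq:kappa}
\kappa(R_n^ap)=\kappa(p),\qquad\kappa(\Phi_zp)=(\Phi_z)_*\kappa(p).
\end{equation}
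It also shows that, for $s\in\Theta$, the measure $\kappa(b,\theta s,x)$ is obtained from $\kappa(b,\theta,x)$ by multiplying with the positive bounded continuous function $f(\,\cdot\,s)/f$, normalizing, and applying $\theta\mapsto\theta s$. Hence the following properties of $p$ do not depend on $\theta$:
\begin{itemize}
\item $\kappa(p)$ is invariant under a flow $(\Phi_{tz})_{t\in\R}$ for some $z\ne0$;
\item $\kappa(p)$ is invariant under a given subgroup of $G$, acting on the factor $X$.
\end{itemize}
They are therefore \emph{tail events} of the walk, by which we mean events that are determined by $(T^nb,x_n)$ for each $n$.

\section{Exponential drift without stationarity}\label{sec:drift}
We now produce unipotent invariance. To allow an induction later, we work in the following setting. Call $(G,\Lambda,\mu)$ \emph{admissible} if all $\bigwedge^k\g$ are split, $\Gamma$ is ergodic on $(X,m_X)$, and $G=\Gamma G^\circ$. Let $\g_*$ be the ideal generated by the vectors $gv-v$ with $g\in\Gamma$ and $v\in\g$. The corresponding connected subgroup $G_*$ is normal in $G$.

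\begin{de}
An infinite walk is \emph{generic} if the following two conditions hold.
\begin{enumerate}[label=(G\arabic*)]
\item Almost surely, there is a compact $Z\subset X$ with $\exc_Z(m)=o(m)$.
\item A subsequence of $\frac1n\sum_{k<n}\nu_k\otimes\nu_k$ converges to a probability measure $\rho'$ that is bounded by a multiple of a $(G_*\times\{e\})$-invariant probability measure $\rho$ with first marginal $m_X$.
\end{enumerate}
\end{de}

Conditioning an infinite walk on a tail event $\mathcal E$ of positive probability gives another infinite walk, whose entrance law is bounded by $\nu_n/\PP(\mathcal E)$. So genericity survives such conditioning.

\begin{prop}\label{prop:drift}
Let $(G,\Lambda,\mu)$ be admissible with $\g^+\ne0$, and consider a generic walk. Then almost surely $\kappa(p)$ is invariant under $(\Phi_{tz})_{t\in\R}$ for some $z\ne0$.
\end{prop}

The proof plays two estimates against each other. The first is that certain thin sets have exponentially small mass. Fix $r\le1$ such that $\exp$ is a diffeomorphism on the ball of radius $3r$, and put
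\[
W_n(b)=\{v\in\g:\norm v<r,\ \norm{b_{1,n}^{-1}v^+}<e^{-\tau n}\}.
\]

\begin{lem}\label{lem:thin}
In the setting of Proposition~\textup{\ref{prop:drift}} there is $c>0$ such that, almost surely, $\nu_b(\exp(W_n(b))x)\le e^{-cn}$ for all large $n$.
\end{lem}
\begin{proof}
Consider the closed sets $\Delta_s=\{(y,\exp(v)y):y\in X,\ \norm{v^0}\le r,\ \norm{v^+}\le s\}$, which decrease to $\Delta_0$. Since $\g^+\ne0$, there is a vector in $\g_*\setminus\g^0$. Its flow is nowhere tangent to an orbit of $L^\circ$, so each flow line meets such an orbit at countably many times. By Fubini's theorem, orbits of $L^\circ$ are null for every $G_*$-invariant probability measure. Hence $\rho(\Delta_0)=0$, and (G2) gives
\[
\liminf_{N\to\infty}\eps_N=0,\qquad\text{where }\eps_N=\nu_N\otimes\nu_N(\Delta_{e^{-\tau N}}).
\]

Let $\calR=\calR(Z,m_0)$, with $m_0$ large, and let $m_0\le n<N$. Take $y$ of law $\nu_N$, independent of $(b,x)$. Then $(b,(x,b_{1,N}y))$ is a walk of length $N$ on $X\times X$. Apply Lemma~\ref{lem:exit} to it with $\Xi(y_1,y_2)=\{v:y_2=\exp(v)y_1\}$. A bound $D=D(Z)$ exists because $\Lambda$ is discrete. The case $\norm{b_{1,N}^{-1}v^+}<e^{-\tau N}$, which the lemma leaves out, has probability at most $\eps_N$. Thus
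\[
\E\bigl[1_\calR\cdot(b_{1,N})_*\nu_N(\exp(W_n(b))x)\bigr]\le O(De^{-\delta\tau n})+\eps_N.
\]
The set $\exp(W_n(b))x$ is open and $(b_{1,N})_*\nu_N\to\nu_b$. Fatou's lemma gives
\[
\E\bigl[1_\calR\cdot\nu_b(\exp(W_n(b))x)\bigr]=O(De^{-\delta\tau n}).
\]
By Borel--Cantelli, the claim holds on $\calR$ with $c=\delta\tau/2$. By (G1) and the law of large numbers, countably many events $\calR(Z,m_0)$ cover almost everything.
\end{proof}

The second estimate is that, in the absence of invariance, few such sets are needed to cover a definite part of $\nu_b$.

\begin{proof}[Proof of Proposition~\textup{\ref{prop:drift}}]
Suppose the claim fails. After conditioning on a tail event, we may assume that almost surely $\kappa(p)$ is invariant under no such flow. Then $\Phi_z$ does not preserve $\kappa(p)$ for any sufficiently small $z\ne0$. Indeed, $\Phi_{kz}=\Phi_z^k$, so invariance under a sequence $z_i\to0$ would give invariance under the flow in a limit direction.

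\textsc{Step 1: Constants.} Take $c$ from Lemma~\ref{lem:thin} and $c_1$ from Proposition~\ref{prop:norms}, and put $c_2=(c_1+\log9)\dim G$. Choose $M$ with $c_2\int\ell\,1_{\ell>M}\dd\mu<c/10$. Then choose $\eps<1/10$ so small that $10\eps Mc_2<c/10$, and that for large $n$ the set $\{1,\dots,n\}$ has at most $e^{cn/10}$ subsets of size at most $5\eps n$. Apply Proposition~\ref{prop:norms} with this $\eps$.

By Lusin's theorem, there are $r_1>0$ and a compact set $\calK\subset B\times\calF\times X$ with $\PP(\calK)\ge1-\eps/(3C)$, on which $\kappa$ is defined and continuous, such that
\begin{equation}\label{eq:noinv}
(\Phi_z)_*\kappa(p)\ne\kappa(p)\qquad\text{whenever }p\in\calK\text{ and }0<\norm{\theta z}\le r_1.
\end{equation}
Call $n$ \emph{good} for $p$ if
\[
\omega\in\Omega_n,\qquad p\in\calK,\qquad\beta_n^\omega\{a:R_n^ap\notin\calK\}<1/(2C).
\]
By \eqref{eq:resample} and Markov's inequality, the expected proportion of indices in $[1,n]$ that are not good has upper limit at most $2\eps$.

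\textsc{Step 2: A gap.} We claim that for each $\eta>0$ there are $s>0$ and $n_0$ with the following property. If $n\ge n_0$ is good for both $p=(\omega,x)$ and $p'=(\omega,\exp(v)x)$, and $\norm v\le s$, then
\begin{equation}\label{eq:gap}
\norm v_n\le r_1\quad\Longrightarrow\quad\norm v_n\le\eta.
\end{equation}
If not, there are such $p_i,p_i'$ with $n_i\to\infty$, $v_i\to0$ and $\eta<\norm{v_i}_{n_i}\le r_1$. Choose $a^i$ as in Proposition~\ref{prop:norms}(iv) such that both $\tilde p_i=R_{n_i}^{a^i}p_i$ and $\tilde p_i'=R_{n_i}^{a^i}p_i'$ lie in $\calK$. These two points have the same path and frame, and they differ by $\exp(\tilde v_i)$ with $\tilde v_i=h_{n_i}^{a^i}v_i$.

Pass to a subsequence along which $p_i$, $\tilde p_i$ and $\tilde v_i$ converge, say $\tilde p_i\to\tilde p=(\tilde b,\tilde\theta,\tilde x)$. Since $v_i^0\to0$, Proposition~\ref{prop:norms}(iv) shows that $\tilde v_i\to\tilde\theta z$ for some $z$ with $\eta/C\le\norm{\tilde\theta z}\le r_1$. Thus $\tilde p_i'\to\Phi_z\tilde p$. As $p_i$ and $p_i'$ have the same limit, \eqref{eq:kappa} and continuity on $\calK$ give
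\[
(\Phi_z)_*\kappa(\tilde p)=\lim_i\kappa(\tilde p_i')=\lim_i\kappa(p_i')=\lim_i\kappa(p_i)=\lim_i\kappa(\tilde p_i)=\kappa(\tilde p).
\]
This contradicts \eqref{eq:noinv} and proves the claim.

\textsc{Step 3: Covering.} Let $v*w$ denote the Baker--Campbell--Hausdorff series. Every term of $w*(-v)$ of degree at least two involves $[v,w]=[v,w-v]$. So there is an absolute constant $r_2\in(0,1)$ such that
\begin{equation}\label{eq:bch}
\norm{w*(-v)}'\le2\norm{w-v}'\qquad\text{for }\norm v',\norm w'\le r_2,
\end{equation}
for every norm $\norm\cdot'$ with $\norm{[v,w]}'\le\norm v'\norm w'$. Take $s$ and $n_0$ from Step~2 for
\[
\eta=\min\{r_2,\ r_1e^{-c_1M}/C\},
\]
and from now on count the indices below $n_0$ as not good. Let $X_\calK$ be the projection of $\calK$ to $X$. Decrease $s$ so that it is smaller than $\eta$ and $r$, and much smaller than the injectivity radius on $X_\calK$.

For large $n$, the following three statements hold together with probability at least $1/3$:
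\begin{itemize}
\item all but at most $5\eps n$ indices in $[1,n]$ are good for $p$;
\item $c_2\sum_{k\le n}\ell(b_k)1_{\ell(b_k)>M}\le cn/10$;
\item $\nu_b(\exp(W_m(b))x)\le e^{-cm}$ for all $m\ge n/2$.
\end{itemize}
Fix $\omega$ such that the set $X'\subset X_\calK$ of $x$ for which they hold has $\nu_b(X')\ge1/3$.

Cut $X_\calK$ into a bounded number of pieces in which any two points satisfy $x'=\exp(v)x$ for a unique $v=v(x,x')$ with $\norm v\le s$. By the \emph{$m$-diameter} of a subset of a piece we mean the supremum of $\norm{v(x,x')}_m$ over its pairs of points. Cut $X'$ according to these pieces, and according to the set $J\subset[1,n]$ of good indices. This gives $O(e^{cn/10})$ cells of $0$-diameter at most $\eta$.

We refine each cell successively, so that after the stage $m\in\{0\}\cup J$ all its parts have $m$-diameter at most $\eta$. Let $m<m'$ be consecutive elements of $\{0\}\cup J$, and put $\lambda=\sum_{m<k\le m'}\ell(b_k)\ge1$.
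\begin{itemize}
\item If $\lambda\le M$, each part has $m'$-diameter at most $Ce^{c_1M}\eta\le r_1$ by Proposition~\ref{prop:norms}(ii). By \eqref{eq:gap} its $m'$-diameter is at most $\eta$, so no cutting is needed.
\item If $\lambda>M$, fix a point $x_*$ in the part. The vectors $v(x_*,x)$ lie in the $\norm\cdot_m$-ball of radius $\eta$, which is covered by at most $(9e^{c_1\lambda})^{\dim G}\le e^{c_2\lambda}$ balls of radius $\eta e^{-c_1\lambda}/4$. We have $v(x,x')=v(x_*,x')*(-v(x_*,x))$. So by \eqref{eq:bch}, these balls cut the part into sets of $m$-diameter at most $\eta e^{-c_1\lambda}$. Their $m'$-diameter is at most $C\eta\le r_1$, hence at most $\eta$ by \eqref{eq:gap}.
\end{itemize}
If $m'-m\ge2$, at least half of the indices in $(m,m']$ are not good. If $m'-m=1$ and $\lambda>M$, then $\ell(b_{m'})>M$. So the sum of the $\lambda$ occurring in the second case is at most
\[
10\eps nM+\sum_{k\le n}\ell(b_k)1_{\ell(b_k)>M}\le\frac{cn}{5c_2}.
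\]
We end up with $O(e^{3cn/10})$ parts in total.

For each of them, $m=\max J$ is at least $n/2$. By Proposition~\ref{prop:norms}(iii), the part is contained in $\exp(W_m(b))x$ for any of its points $x$. Therefore
\[
1/3\le\nu_b(X')=O(e^{3cn/10}e^{-cn/2}),
\]
which is false for large $n$.
\end{proof}

\section{Rigidity and equidistribution}\label{sec:rigidity}
In this section we pass from unipotent invariance to invariance under $G_*$, and then prove the results of the introduction.

\subsection{Invariance under a normal subgroup}
Let $\mathcal Q$ be the set of homogeneous probability measures on $X$ that are invariant and ergodic under a non-trivial $\Ad$-unipotent one-parameter subgroup. We use two theorems about it.
\begin{itemize}
\item (Ratner~\cite{ratner}.) The orbit of any $y\in X$ under such a subgroup equidistributes with respect to a measure in $\mathcal Q$ whose support contains $y$.
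\item (Mozes--Shah~\cite[Theorem~1.1 and its corollaries]{ms}.) If the supports of $\sigma_i\in\mathcal Q$ have a common point, then along a subsequence $\sigma_i$ converges to a homogeneous probability measure $\sigma$, and $\supp\sigma_i\subset g_i\supp\sigma$ for some $g_i\to e$.
\end{itemize}

Each $\sigma\in\mathcal Q$ lives on one orbit of $N_\sigma=\Stab_G(\sigma)^\circ$. Give $G$ a right-invariant metric. Define
\[
\xi(\sigma)=\pm\operatorname{vol}(\supp\sigma)\,e_1\wedge\dots\wedge e_k\ \in\ V\coloneqq\textstyle\bigoplus_i\bigwedge^i\g,
\]
where $e_1,\dots,e_k$ is an orthonormal basis of the Lie algebra of $N_\sigma$. Then $\xi(g_*\sigma)=\pm g\xi(\sigma)$ for $g\in G$. The next lemma is a variant of the discreteness theorem of~\cite{dm} that allows $G$ to be disconnected.

\begin{lem}\label{lem:finite}
For $y\in X$ and $R>0$, only finitely many $\sigma\in\mathcal Q$ satisfy $y\in\supp\sigma$ and $\norm{\xi(\sigma)}\le R$.
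\end{lem}
\begin{proof}
Otherwise, take distinct such $\sigma_i$, of a common dimension $k$, with limit $\sigma$ as in the theorem of Mozes--Shah. A ball of small radius $t$ about $y$ has $\sigma_i$-measure at least $c't^k/R$, with $c'>0$ independent of $i$ and $t$. So $y\in\supp\sigma$ and $\dim\supp\sigma\le k$. The points $g_i^{-1}y\in\supp\sigma$ tend to $y$, so $g_i$ preserves $\sigma$ for large $i$. Then $\supp\sigma_i$ is the connected component of $y$ in $\supp\sigma$ for all large $i$, a contradiction.
\end{proof}

\begin{prop}\label{prop:normal}
If $(G,\Lambda,\mu)$ is admissible, then for every generic walk the measure $\nu_0$ is $G_*$-invariant.
\end{prop}
\begin{proof}
We use induction on $\dim G$. If $\g^+=0$, then $G_*$ is trivial. So assume $\g^+\ne0$.

By Proposition~\ref{prop:drift}, we can choose a unit vector $z$, as a Borel function of $\kappa(p)$, such that the flow $\Phi_{tz}$ preserves $\kappa(p)$. Let $\sigma(p)\in\mathcal Q$ be the limit distribution of the orbit $\exp(t\theta z)x$, and put $N(p)=N_{\sigma(p)}$ and $\xi=\xi(\sigma(p))$. Then $\dim N(p)>0$. Moreover $(b_{1,n}^{-1})_*\sigma(p)$ is a function of $T^np$, and hence so is $\pm b_{1,n}^{-1}\xi$.

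\textsc{Step 1: $N(p)$ is almost surely normal in $G$.} Take $\psi$ from \eqref{eq:deviation} for $V^+$, and write $\int\psi\dd\mu=-3c'$. Given $T^np$, the vector $w=b_{1,n}^{-1}\xi^+$ is fixed up to sign. By Lemma~\ref{lem:entropy}(i), outside an event of probability $o(1)$, the conditional law of $(b_1,\dots,b_n)$ has density at most $e^{\delta c'n/2}$. So \eqref{eq:deviation} with $t=c'n$, together with the law of large numbers, shows that $\norm w\le e^{-c'n}\norm{\xi^+}$ with probability tending to $1$. In particular,
\begin{equation}\label{eq:shrink}
b_{1,n}^{-1}\xi\longrightarrow\xi^0\qquad\text{in probability}.
\end{equation}

Let $\calV(y)$ be the set of vectors $\pm\xi(\sigma)$, where $\sigma\in\mathcal Q$ is such that $y\in\supp\sigma$ and $N_\sigma$ is not normal in $G$. We have $\calV(gy)=g\calV(y)$, and $\calV(y)$ has finitely many points in each bounded set by Lemma~\ref{lem:finite}. Hence the sets
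\[
X_s=\{y\in X:\text{some }\xi'\in\calV(y)\text{ has }\norm{\xi'^0}\le R\text{ and }\norm{\xi'^+}\le s\}
\]
are closed and decrease to $X_0$ as $s\to0$.

Suppose $N(p)$ is not normal with positive probability. By \eqref{eq:shrink}, there are $R$ and $\alpha>0$ such that $\liminf_n\nu_n(X_s)\ge\alpha$ for every $s>0$. The first marginal of $\rho'$ in (G2) then gives mass at least $\alpha$ to $X_0$, so $m_X(X_0)>0$. Let $o$ be the identity coset. As $\calV(o)$ is countable, there is $\xi'\in\calV(o)$ such that $g\xi'\in V^0$ for a set of $g\in G$ of positive Haar measure. By analyticity this holds on a whole component of $G$. Since $G=\Gamma G^\circ$, it holds on all of $G$.

So the stabilizer $G'$ of $\xi'$ contains every conjugate of $\Gamma$. The set $G'\Lambda=\{g:g^{-1}\xi'\in\Lambda\xi'\}$ is closed, because $\Lambda\xi'\subset\calV(o)$. It is dense, because $\Gamma$ has a dense orbit in $X$. Thus $G'\Lambda=G$, and $G'$ is open by Baire's theorem. Hence $G'\supset\Gamma G^\circ=G$. This contradicts the definition of $\calV(o)$.

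\textsc{Step 2: Passing to a quotient.} By Lemma~\ref{lem:finite} applied at $o$, only countably many normal subgroups occur as $N(p)$. Being normal, $N(p)$ is a function of $T^np$ for every $n$. Since $\kappa(p)$ is the conditional law given $\bigcap_n\sigma(T^np)$, it follows that for $\kappa(p)$-a.e.\ $(\theta',x')$ the limit distribution of $\exp(t\theta'z)x'$ is $N(p)$-invariant. Averaging the flow-invariant measure $\kappa(p)$ along the flow shows that $\kappa(p)$ is $N(p)$-invariant.

By \S\ref{sec:tail}, the $N$-invariance of $\kappa(p)$ is a tail event of the walk for each fixed $N$. So we can split the probability space into countably many tail events, on each of which $\kappa(p)$ is invariant under one such group $N$. It suffices to treat the walk conditioned on one of them. Then $\nu_0$ is $N$-invariant, being an average of the $X$-marginals of the $\kappa(p)$.

The group $N$ is closed, connected and normal, and it meets $\Lambda$ in a lattice. So $\Lambda N/N$ is a lattice in $G/N$. The modulus of the determinant of $G$ on the Lie algebra of $N$ is trivial on $\Lambda$, hence on $G$. By Lemma~\ref{lem:subquotient}, the quotient triple is admissible. The projected walk is generic, and $(G/N)_*$ is the image of $G_*$. By induction, for $h\in G_*$ the measures $\nu_0$ and $h_*\nu_0$ have the same projection to $G/\Lambda N$. Both are $N$-invariant, so they are equal.
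\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:entrance}}]
The hypothesis is unchanged by shifting the sequence, so it suffices to treat $\nu_0$. Write $S=S_Y$, with Lie algebra $\mathfrak s$, and identify $Y$ with $S/\Lambda'$ for a lattice $\Lambda'<S$. The triple $(S,\Lambda',\mu)$ is admissible by Lemma~\ref{lem:subquotient}.

\textsc{Step 1: The walk is generic.} If $Z_0$ is compact and its interior has $\nu_Y$-measure above $1-\eps$, then $\limsup_n\nu_n(Z_0)\ge1-\eps$. So $x_n$ visits $Z_0$ infinitely often with probability at least $1-\eps$. Lemma~\ref{lem:excursion} gives (G1).

Let $\rho$ be a limit point of $\frac1n\sum_{k<n}\nu_k\otimes\nu_k$. It is a $(\mu\otimes\mu)$-stationary probability measure with both marginals equal to $\nu_Y$. Since $\nu_Y$ is ergodic, almost every ergodic component of $\rho$ has these marginals too. By Theorem~\ref{thm:known}(i),(iii), such a component is homogeneous, and the Lie algebra $\mathfrak s'$ of its stabilizer is $(H\times H)$-invariant. The first projection of this stabilizer preserves $\nu_Y$ and has an orbit of full measure, so $\mathfrak s'$ projects onto $\mathfrak s$.

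It follows that $\{v:(v,0)\in\mathfrak s'\}$ is an ideal of $\mathfrak s$. It contains $gv-v$ for all $g\in\Gamma$ and $v\in\mathfrak s$, as one sees by applying $(g,e)$ to a vector $(v,v')\in\mathfrak s'$. So $\rho$ is $(S_*\times\{e\})$-invariant, which gives (G2). By Proposition~\ref{prop:normal}, $\nu_0$ is $S_*$-invariant.

\textsc{Step 2: The remaining factor.} Let $N=\overline{S_*}$, $M=\overline{N\Lambda'}$ and $\bar Y=S/M$. An $N$-invariant probability measure on $Y$ lifts to a Radon measure on $S$ that is left $N$-invariant and right $\Lambda'$-invariant. As $N$ is normal in the unimodular group $S$, the lift is right $N$-invariant, hence right $M$-invariant. So the measure is determined by its image in $\bar Y$. It remains to show that the image $\bar\nu_0$ of $\nu_0$ is $S_Y^1$-invariant.

The actions of $\Gamma$ and $S^\circ$ on $\bar Y$ commute, because $N$ acts trivially. An element of $S^\circ$ that fixes a point with dense $\Gamma$-orbit therefore acts trivially. By homogeneity, the same is true of any element of $S^\circ$ with a fixed point. So a quotient of $S^\circ$ acts simply transitively on each of the finitely many components of $\bar Y$. This quotient has finite Haar measure, so it is compact. The homeomorphisms of $\bar Y$ commuting with it form a compact group. Hence the closure $K$ of the image of $\Gamma$ is compact, and it is transitive on $\bar Y$.

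By the Peter--Weyl theorem, the $K$-isotypic subspaces $W$ of $C(\bar Y)$ are finite-dimensional and span a dense subspace. Each of them is $S$-invariant. There are two cases.

Suppose $A_\mu$ has spectral radius less than $1$ on $W$. Then $\bar\nu_0(\phi)=\bar\nu_n(A_\mu^n\phi)\to0$ for $\phi\in W$. So $\bar\nu_0$ and all its $S$-translates vanish on $W$.

Otherwise, $A_\mu$ has an eigenvector in $W$ with an eigenvalue of modulus $1$. By strict convexity, all elements of $\supp\mu$ act on this vector by the same scalar. Since $K$ is transitive, $W$ is a line spanned by a nowhere vanishing function. Then $S$ acts on $W$ by a character that is constant on $\supp\mu$ and trivial on point stabilizers. So $S_Y^1$ acts trivially on $W$.

In both cases $\bar\nu_0$ agrees on $W$ with its $S_Y^1$-translates, which completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:main}}]
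By Proposition~\ref{prop:limits}, $Y\in\calS(\Gamma)$ and the sequence $\mu^{*n}*\delta_x$ is tight. Given $n_i\to\infty$, pass to a subsequence such that $\mu^{*(n_i-k)}*\delta_x\to\nu_k$ for every $k\ge0$, and such that $g^{n_i}S_Y^1$ converges to some $sS_Y^1$ in $A_Y$. Then $(\nu_k)_k$ is an entrance law on $Y$. Every limit point of its Ces\`aro means is a stationary element of $\mathcal M_x$, hence equals $\nu_Y$. By Theorem~\ref{thm:entrance}, $\nu_0$ is $S_Y^1$-invariant.

The fibers of the map $Y\to A_Y$, $s'x\mapsto s'S_Y^1$, are the $S_Y^1$-orbits, and $\mu^{*n}*\delta_x$ is carried by the fiber over $g^nS_Y^1$. So $\nu_0$ is carried by $sS_Y^1x$. Therefore $\nu_0=s_*\nu_x^1=\lim_i(g^{n_i})_*\nu_x^1$, which proves the asymptotic formula. Finally, the powers of a topological generator of $A_Y$ converge only if $A_Y$ is trivial.
\end{proof}

\begin{proof}[Proof of Corollary~\textup{\ref{cor:main}}]
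In (i), aperiodicity gives $\Gamma\subset S_Y^1$, so $A_Y$ is trivial. In (ii), the only infinite member of $\calS(\Gamma)$ is $X$, by \cite[Corollary~1.2]{pss}. The group $S_X=G$ has no non-trivial abelian quotient.
\end{proof}

\begin{proof}[Proof of Corollary~\textup{\ref{cor:fractal}}]
By \cite[Lemma~8.1 and Proposition~8.2]{pss}, the limit defining $\eta$ exists, $\mu$ is $H$-expanding, and $Y=\overline{\Gamma x}$ equals $\overline{Hx}$. The perfect group $H\le S_Y$ maps trivially to $A_Y$ and contains $\Gamma$, so $A_Y$ is trivial. The definition of $\eta$ gives $\delta_{a(n)}*\eta=\eta*\mu^{*n}$. Hence
\[
\delta_{a(n)}*\eta*\delta_x=\eta*(\mu^{*n}*\delta_x)\longrightarrow\eta*\nu_Y=\nu_Y.
\]
Real times follow, since $\{a(t):0\le t\le1\}$ is compact and preserves $\nu_Y$.
\end{proof}

\subsection{Examples}\label{sec:examples}
We finish by showing that the rotation and the moment condition in Theorem~\ref{thm:main} are both needed.

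\begin{ex}
Let $\Gamma_0<\SL_2(\R)$ be a lattice that is free on $g_1,g_2$. Let $\chi\colon\Gamma_0\to\R/\Z$ send both generators to an irrational number $\alpha$. Let $\Lambda$ be the graph of $\chi$ in $G=\SL_2(\R)\times\R/\Z$, and let $\mu$ be uniform on $(g_1,0)$ and $(g_2,0)$. For $x=e\Lambda$, the measure $\mu^{*n}*\delta_x$ is the Dirac mass at $(e,-n\alpha)x$. So $A_Y$ is a circle, and there is no convergence along any arithmetic progression.
\end{ex}

\begin{ex}
Let $X=\SL_2(\R)/\SL_2(\Z)$, $x=\Z^2$ and $0<\alpha<1$. Let $\mu$ charge the identity and a finite generating set of $\SL_2(\Z)$, and give $\diag(2^k,2^{-k})$ mass proportional to $k^{-1-\alpha}$ for $k\ge1$. Then $\mu$ is aperiodic and Zariski dense, and $\int\ell^{\alpha'}\dd\mu<\infty$ for all $\alpha'<\alpha$.

The lattice $g_{i-1}\dotsm g_1\Z^2$ contains $m\Z^2$ for a positive integer $m\le\prod_{j<i}\norm{g_j}$. So if $g_i=\diag(2^k,2^{-k})$, then $g_n\dotsm g_1\Z^2$ has a nonzero vector of length at most $\norm{g_i}^{-1}\prod_{j\ne i}\norm{g_j}$. The variables $n^{-1/\alpha}\sum_{j\le n}\log\norm{g_j}$ are tight, and a single step has $\log\norm{g_i}>tn^{1/\alpha}$ with probability of order $t^{-\alpha}/n$. Taking $t$ large and summing over $i$, we see that with probability bounded below some step satisfies $\log\norm{g_i}\ge n+\sum_{j\ne i}\log\norm{g_j}$. Hence a positive proportion of the mass of $\mu^{*n}*\delta_x$ escapes to infinity. Escape of mass for heavy-tailed walks has been studied by P\'eneau--Sert~\cite{ps}.
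\end{ex}

\appendix
\section{Height functions under a first moment}\label{app}
Here we prove Proposition~\ref{prop:height}. The function is that of Benoist--Quint~\cite{bqrec}, and the treatment of the first moment follows the idea of B\'enard--de Saxc\'e~\cite{bds}. We first isolate a deterministic property.

\begin{lem}\label{lem:det}
Assume \textup{(A)} or \textup{(B)}. There are constants $C,D,c>0$ and a representation $V$ of $H$ without nonzero fixed vectors such that the following holds. For each $K>0$ and each compact $Z_0$, there are $R>0$ and a Borel function $u\colon X\to[0,\infty]$ such that:
\begin{enumerate}
\item $u$ is bounded on $Z_0$, has relatively compact sublevel sets, and satisfies $u(gy)\le u(y)+C\ell(g)$ for $g\in\Gamma$.
\item If $R<u(y)<\infty$, there are at most $D$ nonzero vectors $w_i\in V$ such that $u(gy)\le u(y)-ct$ whenever $g\in\Gamma$, $\ell(g)\le K$, $0\le t\le K$ and $\norm{gw_i}\ge e^t\norm{w_i}$ for all $i$.
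\end{enumerate}
\end{lem}
\begin{proof}
The statement is preserved by pulling back along proper equivariant maps. After enlarging $R$, it is also preserved by taking the maximum over the factors of a product or over the fibers of a finite cover.

Let $\mathfrak s$ be the largest semisimple quotient of $\g$ without compact ideals. By \cite[Lemma~6.1]{bqrec}, $X$ maps properly and equivariantly to the quotient of $\Aut(\mathfrak s)$ by a lattice. Split that lattice, up to finite index, into irreducible ones, and apply Margulis' arithmeticity theorem, as in \cite[\S6]{bqrec} and the proof of \cite[Theorem~6.1]{pss}. This leaves two cases: a non-compact quotient of a simple group of rank one, and $\SL_d(\R)/\SL_d(\Z)$. If $H$ acts trivially on such a space, take $u=0$ on $Z_0$ and $u=\infty$ elsewhere. So assume that it does not.

\textsc{Case 1: Rank one.} By Garland--Raghunathan~\cite{gr}, each $y$ comes equivariantly with a discrete set of volume vectors $v$ of nilradicals of minimal parabolic subalgebras. Their norms are bounded below precisely when $y$ stays in a compact set, and up to sign at most one of them is shorter than a fixed constant. The group $H$ lies in no proper parabolic subgroup, so it fixes no such vector. By compactness of the flag variety, $\norm{v^+}$ is comparable to $\norm v$. Thus $u(y)=\max\{0,\max_v(-\log\norm{v^+})\}$ has the required properties.

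\textsc{Case 2: The space of lattices.} For a highest restricted weight $\lambda$, let $q_\lambda$ be the $H$-equivariant projection of $\bigwedge^*\R^d$ onto the sum of the irreducible subspaces of highest weight $\lambda$. Let $\delta_\lambda$ be the value of $\lambda$ at a fixed interior point of the positive Weyl chamber. Then $q_0$ is the projection onto the fixed vectors, and $\delta_\lambda>0$ for $\lambda\ne0$. The mother inequality \cite[Proposition~3.1]{bqrec} says that for pure wedges $e,f_1,f_2$
\[
\norm{q_\lambda e}\,\norm{q_{\lambda'}(e\wedge f_1\wedge f_2)}\le C_1\max_{\chi+\chi'\ge\lambda+\lambda'}\norm{q_\chi(e\wedge f_1)}\,\norm{q_{\chi'}(e\wedge f_2)}.
\]
Let $\vartheta$ be a large parameter. For $v\in\bigwedge^i\R^d$ put
\[
\abs v_t=\max_\lambda e^{\vartheta i(d-i)+t\delta_\lambda}\norm{q_\lambda v},\qquad\varphi(v)=\sup\{t\in\R:\abs v_t<1\}\in[-\infty,\infty].
\]
Let $u(y)$ be the maximum of $0$ and of $\varphi(v)$ over the nonzero pure wedges $v$ of vectors of the lattice $y$ with degree $0<i<d$. Only primitive wedges matter. By Mahler's criterion the sublevel sets are relatively compact, and $u=0$ on $Z_0$ for large $\vartheta$. We have $\varphi(gv)\le\varphi(v)+C\ell(g)$, with $C$ independent of $\vartheta$. This gives (i).

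Put $c=1/\max_\lambda\delta_\lambda$ and $R=(C+c)K$. Suppose $R<u(y)<\infty$, and let $t_0=u(y)-R$. We claim that, for large $\vartheta$, each degree contains up to sign at most one primitive wedge with $\varphi>t_0$. Two different ones could be written as $e\wedge f_1$ and $e\wedge f_2$, with integral wedges $e,f_1,f_2$ and $e'=e\wedge f_1\wedge f_2\ne0$. By the mother inequality and the strict concavity of $i(d-i)$,
\[
\abs e_{t_0}\abs{e'}_{t_0}\le C_1e^{-2\vartheta}.
\]
So one of $e,e'$ has $\abs\cdot_{t_0}\le C_1^{1/2}e^{-\vartheta}$. For large $\vartheta$, this is impossible in degree $0$ or $d$ by unimodularity. In the other degrees it gives $\varphi>t_0+R=u(y)$. This proves the claim.

For each of these at most $d$ wedges $v$, choose $\lambda\ne0$ such that $q_\lambda v$ determines the value $\varphi(v)$, and take $q_\lambda v$ as one of the $w_i$. Then $\varphi(gv)\le\varphi(v)-ct$ for $g$ and $t$ as in (ii). All other primitive wedges satisfy $\varphi(gv)\le t_0+CK=u(y)-cK$. This gives (ii).
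\end{proof}

\begin{proof}[Proof of Proposition~\textup{\ref{prop:height}}]
By \eqref{eq:deviation}, there is $c'\in(0,1)$ such that $\mu^{*n}\{\norm{gw}<e^{c'n}\norm w\}\to0$ uniformly in $w\in V\setminus\{0\}$. Apply Lemma~\ref{lem:det} with $K=2n\int\ell\dd\mu$ and $t=c'n$. If $R<u(y)<\infty$, then $u(gy)\le u(y)-cc'n$ outside a set of $g$ of $\mu^{*n}$-measure $o(1)$, uniformly in $y$. The variables $\ell(g)/n$ under $\mu^{*n}$ are uniformly integrable, so the exceptional set contributes $o(n)$ to the mean of $u(gy)-u(y)$. Hence $A_\mu^nu\le u-1$ on $\{R<u<\infty\}$ when $n$ is large.
\end{proof}

\end{document}
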